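\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{lema}{Lemma}[section]
\newtheorem{theo}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}[lema]{Remark}
\newtheorem{problem}[lema]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\HL}{H_{\mathrm{Lie}}}
\newcommand{\HA}{H_{\mathrm{Ab}}}

\begin{document}
\title[Limit Cycles of Li\'enard and Abel Equations]{Almost Quadratically Many Limit Cycles in Li\'enard and Abel Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Li\'enard equation $\ddot x+f(x)\dot x+g(x)=0$, with $f$ and $g$ real polynomials of degree at most $d$, can have $d^{2-o(1)}$ nested limit cycles. The best earlier lower bounds that we know are of order $d\log d$. The same construction gives polynomial Abel equations $u'=p(x)u^2+q(x)u^3$ of degree at most $d$ with $d^{2-o(1)}$ isolated closed solutions. In both cases the number of cycles is almost the square of the number of parameters.

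The cycles are born from a canard cycle on which several zero-dimensional integrals vanish. Its rescaled return map is a composition of affine maps and real powers, and every such composition can be approximated in a degree that is linear in its length. The main step is to show that a composition of length $L$ can have $L^{2-o(1)}$ isolated fixed points.
\end{abstract}

\subjclass[2020]{34C07, 34C08, 34E15, 34E17}
\keywords{Li\'enard equation, Abel equation, limit cycle, canard cycle, slow divergence integral, Smale--Pugh problem}

\maketitle

\section{Introduction}

\'Alvarez, Bravo and Marde\v si\'c \cite{ABM} related the vanishing of Abelian integrals on zero-dimensional cycles to the centers of two families of differential equations: Abel equations and slow-fast equations of Van der Pol type. For polynomials, that vanishing problem has since been solved, see \cite{GP}. Behind it stands the problem of counting the limit cycles of these two families, which is the subject of this paper.

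\begin{defi}
Let $\HL(d)$ be the supremum of the number of limit cycles of the \emph{Li\'enard equations}
\begin{equation}\label{eq:lienard}
\ddot x+f(x)\dot x+g(x)=0,\qquad f,g\in\R[x],\quad \deg f,\deg g\le d.
\end{equation}
Let $\HA(d)$ be the supremum of the number of isolated closed solutions of the \emph{Abel equations}
\begin{equation}\label{eq:abel}
u'=p(x)u^2+q(x)u^3,\qquad p,q\in\R[x],\quad \deg p,\deg q\le d.
\end{equation}
A solution is \emph{closed} if it is defined on $[0,1]$ and $u(0)=u(1)$.
\end{defi}

We are interested in the following questions.

\begin{problem}\label{prob1}(Hilbert's sixteenth problem for Li\'enard equations)
How fast does $\HL(d)$ grow?
\end{problem}

\begin{problem}\label{prob2}(Smale--Pugh problem)
How fast does $\HA(d)$ grow?
\end{problem}

Our results are stated in Section~\ref{sec:main}. Both numbers are at least $d^{2-o(1)}$.

Sections~\ref{sec:cost} and \ref{sec:words} contain no differential equations. There we construct short compositions of affine maps and powers with many fixed points. In Section~\ref{sec:arc} we study the passage of orbits along one slow arc. In Section~\ref{sec:canard} we join such arcs into a canard cycle whose return map approximates a given composition.

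Problem~\ref{prob1} has a long history. For $g(x)=x$ it is the case singled out in Smale's thirteenth problem \cite{Sm}. There the bound conjectured by Lins Neto, de Melo and Pugh \cite{LMP} was disproved with canard cycles \cite{DPR}, and the lower bounds remain linear in $d$ \cite{DH}. For general $g$, Han and Romanovski \cite{HR} obtained a lower bound of order $d\log d$. Bounds of the same order come from canard cycles \cite{ACDP}. We know of no better order of growth. For Abel equations, Lins Neto \cite{LN} showed that the number of closed solutions is unbounded, by a construction that is linear in the degree. We refer to \cite{BPY} for the place of Problem~\ref{prob2} in the center problem.

For arbitrary polynomial vector fields of degree $d$, a finite upper bound has been announced in \cite{O}. Lower bounds that exceed the number of parameters by a power of $d$ are due to Liu, Qin and Sun \cite{LQS} and to Lundberg \cite{Lu}, who reaches the order $d^4$. These statements concern all planar fields, and we do not use them.

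The work closest to ours is that of Dumortier and Roussarie \cite{DR}. They discovered that canard cycles with several layers are governed by compositions of translations and powers. Fixed points of such compositions were also studied by Panazzolo \cite{Pa}. What we add is an almost quadratic lower bound for the number of these fixed points, and a realization of arbitrary exponents in a degree that does not depend on them. The canards we use are those of \cite{BCDD}, but we prove the estimates that we need.

\section{Main Results}\label{sec:main}

Our contribution to Problems~\ref{prob1} and \ref{prob2} is the following.

\begin{theo}\label{theo:main}
For all sufficiently large $d$,
\[
\min\{\HL(d),\HA(d)\}\ \ge\ d^{2}\,2^{-20\sqrt{\log_2 d}}.
\]
The limit cycles of \eqref{eq:lienard} can be taken nested.
\end{theo}

The proof splits into two statements. To formulate them we need some terminology.

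\begin{defi}
A \emph{word of length at most $L$} is a composition of increasing affine maps and of at most $L$ maps $X\mapsto X^r$, with real exponents $r>0$. It is considered on an open interval on which every power is applied to a positive number.

A function \emph{has $N$ sign changes} on an interval if it takes nonzero values of alternating signs at some points $s_0<s_1<\dots<s_N$ of that interval.
\end{defi}

A word is an increasing analytic diffeomorphism onto its image. Its inverse has the same length, and lengths add under composition.

\begin{theo}\label{theo:words}
For all integers $n\ge2$ and $j\ge1$ there is a word $W$ of length at most $2n(64n)^j$ such that $W-\id$ has $(n^2-1)^j$ sign changes.
\end{theo}

\begin{theo}\label{theo:real}
Let $W$ be a word of length at most $L$ such that $W-\id$ has $N\ge2$ sign changes. Then some equation \eqref{eq:lienard} with $d=10L+19$ has at least $N$ nested limit cycles, and some equation \eqref{eq:abel} with the same $d$ has at least $N$ isolated closed solutions.
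\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Take $n=2^j$ in Theorem~\ref{theo:words}. Theorem~\ref{theo:real} gives equations of degree at most $2^{j^2+7j+5}$ with at least $(n^2/2)^j=2^{2j^2-j}$ cycles. Given $d$, choose the largest $j$ such that $2^{j^2+7j+5}\le d$. Then $j\le\sqrt{\log_2d}$ and $d<2^{j^2+9j+13}$. Hence the number of cycles is at least $d^22^{-19j-26}$, which gives the claim once $j\ge26$.
\end{proof}

In our examples $g$ has many real zeros. So Theorem~\ref{theo:main} says nothing about the case $g(x)=x$, and it does not decide whether $\HL$ and $\HA$ grow polynomially.

\section{The cost of a displacement function}\label{sec:cost}

In this section we measure the length that a word needs in order to have a given function as the principal part of its displacement. Convergence of smooth functions on an open interval $J$ means uniform convergence, with all derivatives, on compact subsets. The functions are only required to be eventually defined on each compact subset.

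\begin{defi}
Let $\xi$ be a smooth function on $J$. We write $\cost(\xi)\le L$ if there are words $W_\e$ of length at most $L$, given for all small $\e>0$, such that
\[
\frac{W_\e-\id}{\e}\longrightarrow\xi\qquad\text{as }\e\to0.
\]
\end{defi}

No regularity in $\e$ is assumed. Affine functions have cost zero. We think of $\xi$ as a vector field, and write
\[
h^*\xi=\frac{\xi\circ h}{h'},\qquad [\xi,\eta]=\xi\eta'-\xi'\eta.
\]

\begin{lema}\label{lem:rules}
The cost has the following properties.
\begin{enumerate}
\item If $\xi_i\to\xi$ and $\cost(\xi_i)\le L$ for all $i$, then $\cost(\xi)\le L$.
\item $\cost(a\xi+b\eta)\le\cost(\xi)+\cost(\eta)$ and $\cost(a\xi)\le\cost(\xi)$, for $a,b\in\R$.
\item $\cost(h^*\xi)\le\cost(\xi)+2L$ for every word $h$ of length at most $L$ with values in $J$.
\item $\cost([\xi,\eta])\le2\cost(\xi)+2\cost(\eta)$.
\item $\cost(e^{-\lambda s})\le2$ on $\R$, for every $\lambda>0$.
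\end{enumerate}
\end{lema}

\begin{proof}
(1) Exhaust $J$ by compact intervals $K_i$. After passing to a subsequence, $\xi_i$ is defined near $K_i$ and is within $1/i$ of $\xi$ in $C^i(K_i)$. Let $W_{i,\e}$ be words for $\xi_i$. Choose $\e_i\downarrow0$ so that $(W_{i,\e}-\id)/\e$ is within $1/i$ of $\xi_i$ in $C^i(K_i)$ for $\e\le\e_i$. Put $W_\e=W_{i,\e}$ for $\e_{i+1}<\e\le\e_i$.

(2) Let $W_\e$ and $V_\e$ be words for $\xi$ and $\eta$. Then $W_{a\e}$ with $a>0$, $W_\e^{-1}$ and $W_\e\circ V_\e$ are words for $a\xi$, $-\xi$ and $\xi+\eta$ respectively.

(3) Use the words $h^{-1}\circ W_\e\circ h$.

(4) For fixed $\e$, the function $(W_\e^*\eta-\eta)/\e$ has cost at most $2\cost(\xi)+2\cost(\eta)$, by (2) and (3). It tends to $[\xi,\eta]$, so (1) applies.

(5) The map $h_r(s)=(1+\lambda s/r)^r$ is a word of length one, and $\lambda\, h_r^*1=\lambda/h_r'$ tends to $e^{-\lambda s}$ as $r\to\infty$. Apply (3), (2) and (1).
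\end{proof}

\begin{rema}
This calculus is modelled on algebraic complexity theory, where products are computed by commutators \cite{BC} and approximations of this kind are standard \cite{BIZ}.
\end{rema}

\section{Words with many fixed points}\label{sec:words}

Here we prove Theorem~\ref{theo:words}. The next proposition multiplies the number of sign changes by about $n^2$, while it multiplies the cost only by a constant times $n$.

\begin{prop}\label{prop:step}
Assume that $\cost(\xi)\le L$ and that $\xi$ has $N$ sign changes. Then for every $n\ge2$ there is a function $\tilde\xi$, on a subinterval, that has $(n^2-1)N$ sign changes and satisfies
\[
\cost(\tilde\xi)\le64nL+96n^2.
\]
\end{prop}

\begin{proof}
First we choose a polynomial with many positive roots. Every integer $0\le k<n^2$ is uniquely of the form $k=nx+y$, with $0\le x,y<n$. Put
\[
\kappa_k=(2n-1+x-y)(2+2x+2y)>0,
\]
fix $Q>\sum_k\kappa_k$, and define
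\[
\Theta(u)=\sum_{k=0}^{n^2-1}(-1)^k\kappa_kQ^{-k^2}u^k.
\]
At $u=Q^{2i}$, with $0\le i<n^2$, the $k$-th term has modulus $\kappa_kQ^{i^2-(k-i)^2}$. The term $k=i$ exceeds the sum of the others, so $\Theta(Q^{2i})$ has the sign $(-1)^i$.

Let $s_0<\dots<s_N$ be points where $\xi$ alternates in sign. Multiplying $\xi$ by a constant, we may assume that $|\xi(s_i)|>2n^2\log Q$ for all $i$. On each interval $(s_{i-1},s_i)$ the function $e^{-\xi}$ takes the values $1,Q^2,\dots,Q^{2n^2-2}$ at points that follow each other in this order or in the reverse order. Therefore
\begin{equation}\label{eq:changes}
\Theta(e^{-\xi})\quad\text{has $(n^2-1)N$ sign changes on $[s_0,s_N]$.}
\end{equation}

Next we factor the coefficients. Since
\[
(nx+y)^2=(n^2-n)x^2-(n-1)y^2+n(x+y)^2,
\]
we have $(-1)^kQ^{-k^2}=a_xb_yc_{x+y}$, where
\[
a_x=(-1)^{nx}Q^{-(n^2-n)x^2},\qquad b_y=(-1)^yQ^{(n-1)y^2},\qquad c_z=Q^{-nz^2}.
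\]

Let $W_\e$ be words for $\xi$, and fix a relatively compact open interval containing $[s_0,s_N]$. For a large number $\lambda$, put
\[
h_1=W_{n/\lambda},\qquad h_2=W_{1/\lambda},\qquad e_p(s)=e^{-\lambda ps}.
\]
For $t\in\R$ consider the three functions of $s$
\begin{gather*}
A(t)=h_1^*\sum_{x=0}^{n-1}a_xt^x\,e_{x+2n},\qquad
B(t)=h_2^*\sum_{y=0}^{n-1}b_yt^y\,e_{y+1},\\
C(t)=\sum_{z=0}^{2n-2}c_{2n-2-z}\,t^z\,e_{z+1}.
\end{gather*}
By Lemma~\ref{lem:rules}, the costs of $A(t)$ and $B(t)$ are at most $2L+2n$, and the cost of $C(t)$ is at most $4n$. Hence $[[A(t),B(t)],C(t)]$ has cost at most $16L+24n$, for every $t$.

This double bracket is a polynomial in $t$ of degree at most $4n-4$. Let $\xi_\lambda$ be its coefficient of $t^{2n-2}$. By Lagrange interpolation, $\xi_\lambda$ is a linear combination with constant coefficients of the values at $4n-3$ points $t$. Thus
\[
\cost(\xi_\lambda)\le4n(16L+24n)=64nL+96n^2.
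\]
On the other hand, by trilinearity,
\begin{equation}\label{eq:coef}
\xi_\lambda=\sum_{0\le x,y<n}a_xb_yc_{x+y}\,
\big[[h_1^*e_{x+2n},\,h_2^*e_{y+1}],\,e_{2n-1-x-y}\big].
\end{equation}
In every term the three indices add up to $4n$.

It remains to let $\lambda\to\infty$. We have $\lambda(h_1-\id)\to n\xi$ and $\lambda(h_2-\id)\to\xi$, so
\[
h_1^*e_p/e_p\to e^{-pn\xi},\qquad h_2^*e_q/e_q\to e^{-q\xi},
\]
with all derivatives. Apply twice the identity
\[
[e_pu,e_qv]=e_{p+q}\big(\lambda(p-q)uv+[u,v]\big).
\]
For $p=x+2n$, $q=y+1$ and $r=2n-1-x-y$, the resulting leading factor is $(p-q)(p+q-r)=\kappa_{nx+y}$. So \eqref{eq:coef} gives
\[
\frac{\xi_\lambda}{\lambda^2e_{4n}}\longrightarrow e^{-(2n^2+1)\xi}\,\Theta(e^{-\xi})
\]
uniformly on $[s_0,s_N]$. By \eqref{eq:changes}, we can take $\tilde\xi=\xi_\lambda$ for any sufficiently large $\lambda$.
\end{proof}

\begin{rema}
The polynomial $\Theta$ is a weighted section of the partial theta function, a classical source of polynomials with real roots \cite{Hu}. Writing $2xy$ as $(x+y)^2-x^2-y^2$ in order to obtain a convolution is Bluestein's device \cite{Bl}. The saving in the proof comes from the fact that one conjugation by $h_1$ or $h_2$ acts on $n$ exponentials at once. The expensive function $\xi$ is therefore used only $O(n)$ times to produce $n^2$ terms.
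\end{rema}

\begin{proof}[Proof of Theorem~\ref{theo:words}]
The function $\xi(s)=s$ has cost zero and one sign change. After $j$ applications of Proposition~\ref{prop:step} we get a function with $(n^2-1)^j$ sign changes and cost at most
\[
96n^2\sum_{i=0}^{j-1}(64n)^i\le2n(64n)^j.
\]
If $W_\e$ are words for this function and $\e$ is small, then $W_\e-\id$ has the same sign changes.
\end{proof}

\section{Passage along a slow arc}\label{sec:arc}

In this section we estimate the transition from a fast segment to a turning point for the system
\begin{equation}\label{eq:arc}
\dot x=y-F(x),\qquad \dot y=\e k(x),\qquad \e>0.
\end{equation}
All polynomials have degree bounded by a fixed number, and $\|\cdot\|$ is a norm on their coefficients. The data are as follows.
\begin{itemize}
\item A polynomial $F_0$ and points $\ell<m$, with $F_0'>0$ on $[\ell,m)$ and $F_0'(m)=0>F_0''(m)$. We put $h=F_0(\ell)$.
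\item A compact set $\mathcal K$ of polynomials $k$ with $k>0$ on $[\ell,m)$ and $k(m)=0>k'(m)$.
\item A point $\alpha$ of one of two types. \emph{Type $+$} means that $\alpha<\ell$ and $F_0<h$ on $[\alpha,\ell)$. \emph{Type $-$} means that $\alpha>\ell$ and $F_0>h$ on $(\ell,\alpha]$.
\end{itemize}
The \emph{rate} and the \emph{slow divergence integral} of the arc are
\[
a=\frac{F_0'(\ell)}{k(\ell)},\qquad I=\int_\ell^m\frac{F_0'(x)^2}{k(x)}\,dx.
\]

Let $F$ be close to $F_0$, and write $w=y-F(x)$. We shall see that the orbit of $(\alpha,h+\e\theta)$ moves almost horizontally to the point $(\ell,h)$ and then climbs along the graph of $F$ up to $x=m$. We denote by $\Phi(\theta)\ge0$ the limit of $w$ as $x\to m$ along this climb.

\begin{lema}\label{lem:arc}
There are constants $c,C>0$ with the following property. Fix $M>0$ and let $\e$ be small enough. For $k\in\mathcal K$, $|\theta|\le M$ and $\|F-F_0\|\le M\sqrt\e$, the number $\Phi(\theta)$ is defined and depends continuously on $(\theta,F,k)$. Moreover, with $\mu=F'(m)$:
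\begin{enumerate}
\item If $\mu\ge0$, then $\Phi(\theta)\le C\e$. If $\mu\le0$, then $\Phi(\theta)\ge c\max(\e,\mu^2)$.
\item If $\Phi(0)\ge c\e$, then $\Phi$ is positive and smooth, the sign of $\Phi'$ is the type of $\alpha$, and
\[
\e\log|\Phi'(0)|=-I+o(1),\qquad \frac{\Phi'(\theta)}{\Phi'(0)}=e^{a\theta}+o(1).
\]
Here $o(1)$ tends to zero with $\e$, uniformly in $\theta$, $F$ and $k$.
\item For type $+$, we have $w>0$ along the orbit before it reaches $x=m$.
\end{enumerate}
\end{lema}

\begin{proof}
The positive constants $c_i,C_i$ below do not depend on $M$.

\emph{The fast segment.} Put $V(x,y)=(y-F(x))/k(x)$. Choose small numbers $\delta$ and then $\delta'$ such that the following holds on the rectangle $|x-\ell|\le\delta$, $|y-h|\le\delta'$, for all small $\e$. The functions $k$ and $F'$ are bounded below by positive constants, $V_x\le-c_0$, and $V$ is positive on the left side and negative on the right side.

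Let $x_0=\ell\pm\delta$ lie between $\ell$ and $\alpha$. Between $\alpha$ and $x_0$ the quantity $|w|$ stays away from zero and $dy/dx=\e k/w$. So the orbit reaches $x=x_0$ at a height $y_0(\theta)=h+O(\e)$, with $y_0'(\theta)=\e(1+o(1))$.

\emph{The landing.} Inside the rectangle the orbit is a graph $x(y)$, with
\begin{equation}\label{eq:w}
\e\frac{dx}{dy}=V(x,y),\qquad \frac{dw}{dy}=1-\frac{F'(x)}{\e k(x)}\,w.
\end{equation}
It leaves through the top side $y_1=h+\delta'$, at a point $x_1(\theta)$. The second equation shows that $w$ is between two positive constant multiples of $\e$ at this point, and that $w$ stays positive if it starts positive. In particular $x_1(\theta)\to\ell_1$, where $F_0(\ell_1)=y_1$. The variational equation gives
\begin{equation}\label{eq:x1}
x_1'(\theta)=-\frac{y_0'(\theta)}{\e}\,V(x_0,y_0)\,
\exp\Big(\frac1\e\int_{y_0}^{y_1}V_x(x(y),y)\,dy\Big).
\end{equation}

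Let $x_*(y)$ be the solution of \eqref{eq:w} with $w=0$ at $y=h-\delta'$. It does not depend on $\theta$, and $w=O(\e)$ along it. Hence $V_x(x_*(y),y)=-F_0'/k+o(1)$, the right side being taken at the point where $F_0=y$. Since $V_x\le-c_0$, we have $|x(y)-x_*(y)|\le2\delta e^{-c_0(y-y_0)/\e}$.

In the time $\sigma=(y-y_0)/\e$, the function $x$ approaches the solution of $dx/d\sigma=(h-F_0(x))/k(x)$ that starts at $x_0$, and $x_*$ approaches $\ell$. These limits do not depend on $\theta$. By dominated convergence, the quantity
\[
\frac1\e\int_{y_0}^{y_1}\big(V_x(x(y),y)-V_x(x_*(y),y)\big)\,dy
\]
is bounded, and it differs by $o(1)$ from its value at $\theta=0$. Furthermore,
\[
\frac1\e\int_{y_0(\theta)}^{y_0(0)}V_x(x_*(y),y)\,dy=a\theta+o(1).
\]
So \eqref{eq:x1} yields
\begin{equation}\label{eq:landing}
\frac{x_1'(\theta)}{x_1'(0)}=e^{a\theta}+o(1),\qquad
\e\log|x_1'(0)|=-\int_\ell^{\ell_1}\frac{F_0'^2}{k}\,dx+o(1).
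\end{equation}
The sign of $x_1'$ is opposite to the type of $\alpha$.

\emph{The climb.} From $x_1$ on we use $x$ as the independent variable:
\begin{equation}\label{eq:climb}
w'=-F'+\frac{\e k}{w},\qquad \Big(\frac{w^2}{2}\Big)'=-F'w+\e k.
\end{equation}
Put $v=m-x$ and $\mu_+=\max(\mu,0)$. On $[\ell,m]$, for suitable $c_1$ and $C_1\ge1$,
\[
c_1v\le k\le C_1v,\qquad \mu+c_1v\le F'\le\mu+C_1v.
\]
The function $\psi=c_2\e v/(\mu_++v)$ does not increase with $x$. If $c_2<c_1/C_1$, then $w'>0$ wherever $w=\psi$. For $c_2$ small we also have $w(x_1)\ge\psi(x_1)$. Therefore
\begin{equation}\label{eq:barrier}
w\ge \frac{c_2\e v}{\mu_++v}\qquad\text{on }[x_1,m).
\end{equation}
By \eqref{eq:climb}, the derivative of $w^2$ is bounded. Thus $w$ has a limit at $m$, attained uniformly in the parameters. This proves that $\Phi$ is defined and continuous, and it proves (3).

If $\mu\ge0$, then $w'<0$ wherever $w>C_1\e/c_1$, so $\Phi\le C\e$. If $\mu\le0$, then \eqref{eq:barrier} gives $\Phi\ge c_2\e$. In this case we also use that $y$ increases and stays above $F$, which gives
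\[
\Phi\ge F(m-|\mu|/C_1)-F(m)\ge\frac{\mu^2}{2C_1}.
\]
This proves (1).

\emph{The derivative.} Assume that $\Phi(0)\ge c\e$, and consider first the orbit with $\theta=0$. We claim that $w/\e$ is bounded below on $[x_1,m]$ by a positive constant, which may depend on $M$. Recall that $|\mu|=O(\sqrt\e)$. On the range $v\ge\rho\sqrt\e$, for any fixed $\rho>0$, the claim follows from \eqref{eq:barrier}. On the range $v\le\rho\sqrt\e$ with $\rho\le1$, we have $(w^2)'=O(\e^{3/2})$ as long as $w\le c\e$. There $w^2$ can increase by at most $O(\rho\e^2)$. For $\rho$ small, $w$ cannot climb from $c\e/2$ to $c\e$, so $w\ge c\e/2$. The claim follows.

By \eqref{eq:landing}, the difference $x_1(\theta)-x_1(0)$ is exponentially small in $1/\e$. The distance between two solutions of $dy/dx=\e k/(y-F)$ with $w>0$ does not increase on $[\ell,m]$. So the orbit with parameter $\theta$ is exponentially close to the orbit with parameter $0$ during the whole climb, and it obeys a similar lower bound. In particular it crosses $x=m$ transversally, $\Phi$ is smooth, and
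\begin{equation}\label{eq:Phi}
\Phi'(\theta)=-x_1'(\theta)\,\frac{\e k(x_1)}{w(x_1)}\,
\exp\Big(-\int_{x_1}^m\frac{\e k}{w^2}\,dx\Big).
\end{equation}
By the same closeness, the product of the last two factors equals $1+o(1)$ times its value at $\theta=0$.

Finally, the second equation in \eqref{eq:w} shows that $w/\e=k/F_0'+o(1)$ on compact subsets of $(\ell_1,m)$. Since $\e/w$ is bounded,
\[
\e\int_{x_1}^m\frac{\e k}{w^2}\,dx=\int_{\ell_1}^m\frac{F_0'^2}{k}\,dx+o(1).
\]
Together with \eqref{eq:landing} and \eqref{eq:Phi}, this proves (2).
\end{proof}

For $a\ne0$ we write
\[
E_a(\theta)=\frac{e^{a\theta}-1}{a}.
\]
Integrating the second estimate in (2), we obtain
\begin{equation}\label{eq:E}
\Phi(\theta)-\Phi(0)=\Phi'(0)\big(E_a(\theta)+o(1)\big).
\end{equation}

\section{Canard cycles with a prescribed return map}\label{sec:canard}

We now prove Theorem~\ref{theo:real}. We look for a system
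\begin{equation}\label{eq:sf}
\dot x=y-F(x),\qquad \dot y=-\e g(x),
\end{equation}
which is equivalent to the Li\'enard equation $\ddot x+F'(x)\dot x+\e g(x)=0$. This class of systems is preserved by the symmetries $(x,t)\mapsto(-x,-t)$ and $(x,y)\mapsto(-x,-y)$.

\begin{proof}[Proof of Theorem~\ref{theo:real}]
We may assume that $W$ contains exactly $L$ powers. Then $L\ge1$, because $N\ge2$.

\medskip
\emph{Step 1. A normal form for the word.}
After an affine conjugation, $W$ is a composition of $L$ blocks $X\mapsto(\beta_jX+\gamma_j)^{r_j}$, with $\beta_j>0$. Its values are positive, so $W-\id$ is positive where $X\le0$. Hence the $N$ sign changes can be taken at positive points.

Choose a fixed point $X_0>0$, and let $X_1,\dots,X_L=X_0$ be its successive images under the blocks. In the coordinates $\theta=\log(X/X_j)$, the $j$-th block takes the form
\begin{equation}\label{eq:block}
T_j=E_{b_j}^{-1}\circ(\kappa_jE_{a_j}),\qquad a_j=1,\quad b_j=1/r_j,\quad \kappa_j>0.
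\end{equation}
We add two maps, which will serve to close the orbits:
\begin{equation}\label{eq:close}
T_{L+1}=E_{-b_{L+1}}^{-1}\circ(\kappa_{L+1}E_{-a_{L+1}}),\qquad
T_0=E_{b_0}^{-1}\circ(\kappa_0E_{a_0}),
\end{equation}
where $\kappa_0=\kappa_{L+1}=-1$. We choose the four positive numbers $a_0,b_0,a_{L+1},b_{L+1}$ very small, so that both maps are close to $\theta\mapsto-\theta$. Then the two maps
\begin{equation}\label{eq:two}
T_L\circ\dots\circ T_1\qquad\text{and}\qquad T_0\circ T_{L+1}\circ T_L\circ\dots\circ T_1
\end{equation}
are defined near a compact interval $K$, and the displacement of each has $N$ sign changes on $K$. With the $\kappa_j$ fixed, this remains true when the vector $(a_j,b_j)_{0\le j\le L+1}$ varies in an open neighborhood $U$ of the chosen one.

\medskip
\emph{Step 2. The slow curve.}
Put
\[
F_0(x)=(x-R)\prod_{i=0}^{2L+1}(x-i).
\]
All its critical points are real and simple. There is a maximum $m_j\in(2j,2j+1)$ for $0\le j\le L$, and the last critical point is a minimum $m_{L+1}\in(2L+1,R)$. We fix $R$ so large that this minimum is strictly the lowest one.

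Choose a level $h<0$ above this minimum and below all the other minima. Let $\ell^*<0$ and $\ell^{**}\in(2L+1,m_{L+1})$ be the two smallest solutions of $F_0=h$. Then $F_0>h$ on $(\ell^*,\ell^{**})$. Consider the disjoint intervals
\[
J_0=[\ell^*,1],\qquad J_j=[2j,2j+1]\quad(1\le j\le L),\qquad J_{L+1}=[\ell^{**},R].
\]
The point $m_j$ divides $J_j$ into two \emph{arcs}. For $j\le L$ we call the left one \emph{incoming} and the right one \emph{outgoing}. For $j=L+1$ the names are exchanged.

Choose points $\alpha_j\in(2j+1,2j+2)$ for $0\le j<L$, and $\alpha_L\in(2L+1,R)$, in such a way that $F_0(\alpha_0)=F_0(\alpha_L)$. Choose also $\alpha_{L+1}\in(\ell^*,\ell^{**})$. Let $\Sigma_j$ be a short vertical segment centered at $(\alpha_j,h_j)$, where $h_j=0$ for $j\le L$ and $h_{L+1}=h$. We put $\Sigma_{-1}=\Sigma_{L+1}$.

The canard cycle runs as follows. It passes over the hills $J_0,\dots,J_L$ from left to right, and jumps from each one to the next at height $0$. It then jumps to $x=R$ and goes through the valley $J_{L+1}$ from right to left. Finally it jumps back to $J_0$ at height $h$. The passage along $J_j$ leads from $\Sigma_{j-1}$ to $\Sigma_j$.

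\medskip
\emph{Step 3. The choice of $g$.}
Let $g_0$ be the monic polynomial of degree $2L+3$ that vanishes at $m_0,\dots,m_{L+1}$ and at one point in each gap between consecutive intervals $J_j$. On $J_j$ it has the sign of $x-m_j$.

Number the $2L+4$ arcs by an index $i$. Let $z_i$ be the endpoint of the $i$-th arc other than $m_j$, and let $\zeta_i$ be an interior point of that arc. We take
\begin{equation}\label{eq:g}
g=g_0\prod_i\big((x-z_i)^2+\tau\rho_i\big)\big((x-\zeta_i)^2+\eta_i\big),
\end{equation}
with positive parameters $\tau,\rho_i,\eta_i$. Its degree is $10L+19$. The first quadratic factor controls the rate $|F_0'(z_i)/g(z_i)|$ of the arc. The second one controls the integral $I_i$ of $F_0'^2/|g|$ over the arc.

Indeed, suppose first that all $\eta_i$ are zero. As $\tau\to0$, the $i$-th rate multiplied by $\tau$ tends to $A_i/\rho_i$, where $A_i>0$ does not depend on the $\rho$'s. Choose the $\rho_i$ so that these limits are $a_j$ on the incoming arc of $J_j$ and $b_j$ on the outgoing arc. Then fix $\tau$ so small that the vector of rates, multiplied by $\tau$, lies in $U$. For all small $\eta_i>0$ this vector stays in a compact subset of $U$.

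As all the $\eta$'s tend to zero, $I_i=(B_i+o(1))\eta_i^{-1/2}$, with constants $B_i>0$. Put $\eta_i=\eta\Lambda^{\nu_j}$ on the incoming arc of $J_j$ and $\eta_i=\eta\Lambda^{-\nu_j}$ on the outgoing arc, where $\nu_j\in[-1,1]$. We fix first $\Lambda$ large and then $\eta$ small. Then, for all values of the other $\nu$'s,
\begin{equation}\label{eq:sign}
\pm\big(I_j^{\mathrm{out}}-I_j^{\mathrm{in}}\big)>0\qquad\text{when }\nu_j=\pm1.
\end{equation}
From now on $g$ depends only on $\nu\in[-1,1]^{L+2}$.

\medskip
\emph{Step 4. A closed orbit with prescribed multipliers.}
We need polynomials $S_0,\dots,S_{L+1}$ of degree at most $2L+5$ such that $S_j'(m_i)=\delta_{ij}$ and $S_j(\alpha_0)=S_j(\alpha_L)$. To get them, take for $S_j'$ a Lagrange polynomial plus a suitable multiple of $\prod_i(x-m_i)^2$. Put
\[
F=F_0+\sum_j\mu_jS_j,\qquad |\mu_j|\le M_0\sqrt\e.
\]

After applying the symmetries where necessary, each arc, together with its adjacent segment $\Sigma$, satisfies the assumptions of Section~\ref{sec:arc}. The incoming arcs of $J_0$ and $J_{L+1}$ are of type $-$, and all other arcs are of type $+$. For the two arcs of $J_j$, the number $\mu$ in Lemma~\ref{lem:arc} takes the opposite values $\mu_j$ and $-\mu_j$.

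Parametrize $\Sigma_j$ by $y=h_j+\e\tau\theta$. Let $\Phi_j$ and $\Psi_j$ be the functions of Section~\ref{sec:arc} for the incoming and the outgoing arc of $J_j$, written in this parameter. They give the distance from the point $(m_j,F(m_j))$ at which the line $x=m_j$ is reached by the forward orbit from $\Sigma_{j-1}$ and by the backward orbit from $\Sigma_j$. Both distances are measured upwards for $j\le L$, and downwards for $j=L+1$.

Take constants $c,C$ valid for all the arcs, and fix $M_0$ with $cM_0^2>C$. We claim that for every small $\e$ the equations
\begin{equation}\label{eq:match}
\Phi_j(0)=\Psi_j(0),\qquad \Phi_j'(0)=\kappa_j\Psi_j'(0),\qquad 0\le j\le L+1,
\end{equation}
have a solution in the box $P=\{|\mu_j|\le M_0\sqrt\e,\ |\nu_j|\le1\}$.

By Lemma~\ref{lem:arc}(1), the continuous function $\Phi_j(0)-\Psi_j(0)$ has opposite constant signs on the two faces $\mu_j=\pm M_0\sqrt\e$. Let $Z_j\subset P$ be its zero set. One of the two arcs always has $\mu\le0$, so on $Z_j$ the common value of $\Phi_j(0)$ and $\Psi_j(0)$ is at least $c\e$. Hence Lemma~\ref{lem:arc}(2) applies to both arcs. It shows that on $Z_j$ the quotient $\Phi_j'(0)/\Psi_j'(0)$ has the sign of $\kappa_j$, and that
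\[
D_j:=\e\log\frac{\Phi_j'(0)}{\kappa_j\Psi_j'(0)}=I_j^{\mathrm{out}}-I_j^{\mathrm{in}}+o(1).
\]
The error term is continuous on the compact set $Z_j$. By Tietze's theorem it extends continuously to $P$ with the same bound, and this extends $D_j$ to $P$. By \eqref{eq:sign}, for small $\e$ the extension has opposite constant signs on the two faces $\nu_j=\pm1$.

The Poincar\'e--Miranda theorem \cite{K} says that $n$ continuous functions on an $n$-dimensional box have a common zero if the $i$-th function has opposite constant signs on the $i$-th pair of faces, for every $i$. Applied to the $2L+4$ functions $\Phi_j(0)-\Psi_j(0)$ and $D_j$, it proves the claim.

\medskip
\emph{Step 5. Counting the cycles.}
Take solutions of \eqref{eq:match} along a sequence $\e\to0$ for which $\nu$ converges. The rates multiplied by $\tau$ converge to a vector in $U$, which we again denote by $(a_j,b_j)$.

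The transition map from $\Sigma_{j-1}$ to $\Sigma_j$ is $\Psi_j^{-1}\circ\Phi_j$. We have $E_{a/\tau}(\tau\theta)=\tau E_a(\theta)$. So by \eqref{eq:E} and \eqref{eq:match}, the transition map converges to the map $T_j$ of \eqref{eq:block} or \eqref{eq:close}, uniformly on compact subsets of the domain of $T_j$. The minus signs in the indices of $T_{L+1}$ come from the symmetry that reverses $y$.

It follows that the transition map $\Sigma_0\to\Sigma_L$ and the return map $\Sigma_0\to\Sigma_0$ converge on $K$ to the two maps \eqref{eq:two}. For small $\e$ both are analytic on $K$, and the displacement of each has $N$ sign changes. So each has at least $N$ isolated fixed points.

The fixed points of the return map give limit cycles of \eqref{eq:sf}. They are distinct and nested, since a closed orbit meets the transversal $\Sigma_0$ only once. The degrees of $F'$ and $g$ are at most $10L+19$.

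Between $\Sigma_0$ and $\Sigma_L$ all arcs are of type $+$. By Lemma~\ref{lem:arc}, the orbits are there graphs over $[\alpha_0,\alpha_L]$ on which $w=y-F(x)$ is positive. The function $u=1/w$ satisfies
\[
u'=F'(x)u^2+\e g(x)u^3.
\]
Since $F(\alpha_0)=F(\alpha_L)$ and $h_0=h_L$, the condition $u(\alpha_0)=u(\alpha_L)$ says exactly that $\theta$ is a fixed point of the transition map. An affine change of $x$ takes $[\alpha_0,\alpha_L]$ to $[0,1]$, and we obtain $N$ isolated closed solutions of an equation \eqref{eq:abel}.
\end{proof}

\begin{rema}
Let $G$ be a primitive of $F_0'^2/g$ on $J_j$, where $1\le j\le L$. Then $I_j^{\mathrm{out}}-I_j^{\mathrm{in}}=G(2j+1)-G(2j)$ is the integral of $G$ on a simple zero-dimensional cycle in the fiber $F_0^{-1}(0)$. The identical vanishing of such an integral, on all nearby fibers, is the condition for a tangential canard center in \cite{ABM}. In our construction these $L$ integrals vanish in the limit $\e\to0$, and they are required to do so on a single fiber only. The limit cycles are counted by the terms of order $\e$.
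\end{rema}

\section{Concluding remarks and open problems}

Theorem~\ref{theo:real} reduces lower bounds for $\HL$ and $\HA$ to an elementary question. Let $N(L)$ be the largest number of sign changes of $W-\id$ among words of length $L$. We have shown that $N(L)\ge L^{2-o(1)}$. Any improvement passes at once to Li\'enard and Abel equations. In particular, if $N(L)$ is not bounded by a polynomial, then neither are $\HL$ and $\HA$. It would be enough to have versions of Proposition~\ref{prop:step} in which the number of sign changes is multiplied by an arbitrarily large power of the factor that multiplies the cost. We have not been able to go beyond the square.

The zeros of $g$ are essential in Section~\ref{sec:canard}, because each power in the word uses its own turning point. For $g(x)=x$ a closed orbit crosses the curve $y=F(x)$ only twice, and it cannot alternate many times between attracting and repelling arcs. Whether classical Li\'enard equations can have a superlinear number of limit cycles is left open here.

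Finally, our cycles arise from a singular limit. They do not arise from a focus, so they give no information on the Bautin index. It would be interesting to know whether the multiplicity of the zero solution of \eqref{eq:abel} can also grow faster than the number of parameters.

\end{document}
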